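# Einstein-Hermitian metrics on Hilbert bundles and the fundamental groups of Godeaux and Campedelli surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The algebraic fundamental groups of numerical Godeaux and Campedelli surfaces have long been known to be finite. In this paper we prove that their topological fundamental groups are finite. We apply the continuity method of the Kobayashi-Hitchin correspondence to bundles of infinite rank. The weak holomorphic subbundles which obstruct it turn out to have finite rank, and this gives a Bogomolov inequality for quotients of flat Hilbert bundles.

MSC classes: 14J29, 14F35, 53C07.

## 1. Introduction

A minimal complex surface $S$ of general type with $p_g=0$ has $q=0$ and $\chi(\mathcal O_S)=1$. It is called a *numerical Godeaux surface* if $K^2=1$ and a *numerical Campedelli surface* if $K^2=2$. Miyaoka [Mi] and Reid [Re1] showed that the algebraic fundamental group is cyclic of order at most $5$ in the first case. By work of Beauville, Reid and Xiao, it has order at most $9$ in the second (see [Be], [Re2], [MP], [BCP]).

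These results come from the canonical maps of finite étale covers, so they control only the finite quotients of $\pi_1(S)$. However, the fundamental group of a projective surface need not be residually finite [To]. The topological fundamental group has been computed for many explicit families, but its finiteness in general is an open problem in the survey [BCP]. Our main theorem, proved in Subsection 8.3, settles it.

**Theorem 1.1.** *A minimal complex surface of general type with $p_g=0$ and $K^2\le2$ has finite topological fundamental group.*

The results above and Freedman's theorem [Fr] then give the following.

**Corollary 1.2.** *The group $\pi_1(S)$ is cyclic of order at most $5$ if $K^2=1$, and has order at most $9$ if $K^2=2$. If moreover $H_1(S,\mathbb Z)=0$, then $S$ is simply connected and homeomorphic to $\mathbb CP^2\#(9-K^2)\overline{\mathbb CP}{}^2$.*

We replace finite covers by flat unitary Hilbert bundles, as in the $L^2$ methods of Gromov [Gr] and Kollár [Ko]. The new tool concerns the *finite quotients* of such a bundle, which are its torsion-free coherent quotients (Definition 3.1).

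**Theorem 1.3.** *Let $X$ be a smooth projective surface and $\alpha$ a smooth closed semipositive $(1,1)$-form with $\int\alpha^2>0$. Let $F$ be a finite quotient of a flat unitary Hilbert bundle $E$. Assume that $c_1(G)\cdot\alpha\ge c_1(F)\cdot\alpha$ for every finite quotient $G$ of $E$ which dominates $F$. Then $\mathrm{ch}_2(F)\ge0$.*

The method is that of Uhlenbeck and Yau [UY], [LT]. We follow Goto [Go], who applied it to generalized holomorphic bundles by testing stability only on the weak subbundles which the equation itself produces. Goto's subbundles respect a generalized holomorphic structure. Ours have finite rank, so they have integral Chern classes, and for $K^2\le2$ the Hodge index theorem leaves no room for them. Using Bogomolov's inequality to control zeros of sections is an idea of Reider [Rd]. Einstein-Hermitian Hilbert bundles over curves have been constructed by a different method by Liu and Ma [LM].

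There are surfaces with $p_g=0$, $K^2=4$ and infinite fundamental group [BCP]. We do not settle the intermediate case $K^2=3$.

The paper is arranged in the following way. Section 2 reviews Hilbert bundles and von Neumann dimension. Section 3 shows that weak subbundles of finite rank come from finite quotients, and Section 4 computes their Chern forms. Section 5 gives the variation formulas, and Section 6 carries out the continuity method and proves Theorem 1.3. Section 7 derives vanishing theorems on $S$, which Section 8 applies to the universal cover.

## 2. Hilbert bundles and Hilbert modules

### 2.1. Hilbert bundles

Let $X$ be a smooth projective surface with a Kähler form $\omega$. Put $d\mu=\omega^2/2$, $\mathrm{Vol}=\int d\mu$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A *Hilbert bundle* $V$ is a locally trivial holomorphic bundle whose fibre is a separable Hilbert space. We write $\|\cdot\|$, $|\cdot|$ and $|\cdot|_1$ for the operator, Hilbert-Schmidt and trace norms. Function spaces of endomorphisms are taken with the Hilbert-Schmidt norm. A smooth endomorphism of bounded rank is smooth for all three norms, since its derivatives also have bounded rank.

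Given a smooth Hermitian metric, let $\Theta$ be $\frac i{2\pi}$ times the Chern curvature. The *mean curvature* $\mathcal K$ is defined by $\Theta\wedge\omega=\mathcal K\,d\mu$. We compute in normal coordinates, scaled so that $\mathcal K=\sum_j[\nabla_j,\nabla_{\bar j}]$, and set
$$\Delta=\tfrac12\sum_j(\nabla_j\nabla_{\bar j}+\nabla_{\bar j}\nabla_j).$$
The principal part of $\Delta$ is scalar, so the Schauder estimates follow from the scalar ones by applying unit linear functionals.

A unitary representation of $\pi_1(X)$ defines a *flat* Hilbert bundle. We call it *weakly mixing* if it has no nonzero finite dimensional subrepresentation.

### 2.2. Von Neumann dimension

We use the following facts on Hilbert modules of finite dimension over a von Neumann algebra with a faithful finite trace $\tau$ [Lü].

Closed densely defined module maps can be added and composed, after taking closures, and they satisfy $\dim\ker+\dim\overline{\mathrm{im}}=\dim(\text{source})$. An injective map between modules of equal dimension has an inverse of the same kind. The inverse is bounded if the map is bounded below.

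The Fuglede-Kadison determinant $\det A=\exp\tau(\log(A^*A)^{1/2})$ is multiplicative. Hence $\log\det A(z)$ is pluriharmonic for a holomorphic family of bounded invertible module maps.

## 3. Finite quotients and weak holomorphic subbundles

**Definition 3.1.** A *finite quotient* of $V$ is a surjection of $\mathcal O(V)$ onto a torsion-free coherent sheaf $G$ which locally factors through a holomorphic bundle map $V\to\mathcal O^b$. It *dominates* a finite quotient $F$ if $\mathcal O(V)\to F$ factors through $G$.

**Lemma 3.2.** *Let $\varphi:V\to\mathcal O^r$ be a holomorphic bundle map on an open set. Its image sheaf $\mathcal I$ is coherent. Locally, $\varphi$ is the composition of a holomorphic bundle map $V\to\mathcal O^b$ and a surjection $\mathcal O^b\to\mathcal I$.*

*Proof.* Write $V=B\times H$ over a ball. After shrinking $B$, the Noether property shows that the sheaf generated by the sections $\varphi v$, $v\in H$, is generated by finitely many of them, say $m_1,\dots,m_b$. Its sections are closed under locally uniform limits, so it equals $\mathcal I$.

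Let $B'\Subset B$. By Cartan's Theorem B and the open mapping theorem, we can solve $\varphi v=\sum a_im_i$ holomorphically with $\|a\|_{L^2(B')}\le C|v|$. The solution of least norm is linear in $v$, and it defines the required bundle map. ∎

**Proposition 3.3.** *Let $p\in L^2_1$ be a field of orthogonal projections of $V$ of finite rank $r$, with $(1-p)\nabla_jp=0$ for all $j$. Then there is a finite quotient of rank $r$ whose fibrewise kernel is $\ker p$ almost everywhere.*

*Proof.* The metric identifies $\operatorname{im}p$ with a weak holomorphic subbundle of $V^*$, a notion which does not depend on the metric. It suffices to find local holomorphic sections spanning its $r$-th exterior power almost everywhere. Indeed, contraction then gives $r$ holomorphic sections of $V^*$ spanning the subbundle almost everywhere. The images of the resulting maps $V\to\mathcal O^r$ glue together, and Lemma 3.2 applies.

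We may thus assume that $p$ is a projection of rank one of a fixed Hilbert space $H$ over a ball, with $(1-p)\partial_{\bar j}p=0$. If $\dim H<\infty$, then $p$ agrees almost everywhere with a meromorphic map to $\mathbb P(H)$ by the theorem of Uhlenbeck and Yau ([UY, §7]; see also [Po]). We reduce to this case.

We have $\partial_jp=[\partial_jp,p]$ and $\partial_{\bar j}p=[p,\partial_{\bar j}p]$. Differentiating and adding gives $\partial_j\partial_{\bar j}p=[\partial_jp,\partial_{\bar j}p]\in L^1$. Put $\square=\sum\partial_j\partial_{\bar j}$ and $e(p)=\sum|\partial_jp|^2$. For a constant positive invertible operator $A$, let $p_A$ be the projection onto $A^{1/2}\operatorname{im}p$. The chain rule gives
$$\square\log\operatorname{tr}(Ap)=e(p_A)-e(p).\tag{3.1}$$

Choose an orthonormal basis of $H$ and let $P_n$ be the projection to the first $n$ coordinates. Put $u_n=\log\operatorname{tr}(P_np)$. We may assume that $u_1>-\infty$ on a set of positive measure. Apply (3.1) with $A=P_n+\delta$. After adding a potential of $e(p)$, the functions $\log\operatorname{tr}(Ap)$ are subharmonic. Letting $\delta\to0$, we get $u_1\in L^1_{loc}$.

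Since $u_1\le\log\operatorname{tr}(Ap)\le\log2$ for $\delta\le1$, formula (3.1) bounds $e(p_A)$ in $L^1_{loc}$ uniformly in $n$ and $\delta$. Therefore $P_n\operatorname{im}p$ is a weak holomorphic subbundle of $\mathbb C^n$. It is spanned by a holomorphic map $\sigma_n$ with isolated zeros, and $\square\log|\sigma_n|^2$ has locally bounded mass, uniformly in $n$. The first coordinate of $\sigma_n$ satisfies
$$\log|\sigma^1_n|^2=\log|\sigma_n|^2+u_1-u_n .$$
So the divisors of the $\sigma_n^1$ have locally bounded area. They increase with $n$, and hence stabilize on a smaller ball. There we multiply by units to arrange that $\sigma_n^1=\sigma^1$ for all large $n$, so that $P_n\sigma_{n+1}=\sigma_n$. The subharmonic functions $\log|\sigma_n|^2$ lie below the integrable function $\log|\sigma^1|^2-u_1$, so they are locally uniformly bounded above. Thus $\sigma_n$ converges to a holomorphic map to $H$ spanning $\operatorname{im}p$. ∎

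## 4. Chern forms of finite quotients and of their kernels

Away from a finite set, a finite quotient $V\to G$ is a surjection of bundles. Let $p$ be the orthogonal projection whose kernel is the kernel of this surjection.

**Proposition 4.1.** *We have*
$$c_1(G)\cdot\omega=\int_X\Big(\operatorname{tr}(p\mathcal K)+\sum_j|\nabla_jp|^2\Big)d\mu .$$
*If $V$ is flat, then $c_1(G)$ is nef. If $V$ is also weakly mixing and $G\ne0$, then $c_1(G)$ is not numerically trivial.*

*Proof.* The map $\sigma:\wedge^rV\to\det G$, where $r=\operatorname{rank}G$, has isolated zeros. The function $\log|\sigma|^2$ is quasi-plurisubharmonic, so the curvature current of the quotient metric on $\det G$ has no mass at these zeros. The formula follows from the Gauss-Codazzi equation.

If $V$ is flat, this current is positive and is smooth off a finite set, so its class is nef. If the class vanishes, then $p$ is parallel. Removing a finite set does not change $\pi_1(X)$, so we obtain a subrepresentation of dimension $r$. ∎

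**Proposition 4.2.** *Let $F$ be a finite quotient of a flat bundle $E$. Then the kernel of $\mathcal O(E)\to F$ is the sheaf of sections of a Hilbert bundle $M$ with the following properties.*

1. *$M$ has a metric whose curvature has bounded rank and satisfies $\int\operatorname{tr}\Theta\wedge\Theta=-2\,\mathrm{ch}_2(F)$.*
2. *Each finite quotient $Q$ of $M$ lies in a sequence $0\to Q\to G\to F\to0$, where $G$ is a finite quotient of $E$ dominating $F$.*
3. *Each finite quotient $Q$ of $M^*$ has $c_1(Q)\cdot\omega\ge0$.*

*Proof.* Take a locally free resolution $0\to F_1\to F_0\to F\to0$. Locally $E\to F$ lifts to a bundle map $E\to F_0$. By Lemma 3.2, two lifts differ by a bundle map $E\to F_1$. Hence $\tilde E=E\times_FF_0$ is a Hilbert bundle, and we have exact sequences of bundles
$$0\to F_1\to\tilde E\to E\to0,\qquad 0\to M\to\tilde E\to F_0\to0 .$$

(1) Give $\tilde E$ a direct sum metric by splitting the first sequence smoothly, and restrict it to $M$. Both second fundamental forms have bounded rank, so the curvature of $M$ has bounded rank. By the Bianchi identity and Stokes' theorem, $\int\operatorname{tr}\Theta\wedge\Theta$ is unchanged when a smooth Hilbert-Schmidt valued $1$-form is added to a connection. Comparing the direct sum connections on $F_1\oplus E$ and $M\oplus F_0$ gives the formula.

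(2) Put $G=\mathcal O(E)/\ker(M\to Q)$. It is a finite quotient because both sequences split holomorphically over small open sets.

(3) There is a nonzero holomorphic map $(\det Q)^{-1}\to\wedge^rM\to\wedge^rE$. Since $\wedge^rE$ is flat, $\det Q$ is pseudoeffective. ∎

## 5. Variation of the mean curvature

Let $h_0$ be a metric on $V$ whose curvature has bounded rank. Let $s$ be a smooth Hermitian Hilbert-Schmidt endomorphism, and put $f=e^s$ and $h_f=h_0(f\cdot,\cdot)$. Then $\mathcal K_f=\mathcal K_0-\sum\nabla_{\bar j}(f^{-1}\nabla_jf)$. For $\varepsilon>0$ we consider the equation
$$\mathcal K_f+\varepsilon\log f=0.\tag{5.1}$$
Multiplication by $f$ puts it in the Hermitian form
$$\Delta f=\sum_j(\nabla_jf)^*f^{-1}\nabla_jf+\tfrac12(f\mathcal K_0+\mathcal K_0f)+\varepsilon f\log f.\tag{5.2}$$

At each point $s$ has an orthonormal eigenbasis, with eigenvalues $x_a$. For a smooth function $\varphi$ with $\varphi(0)=0$, let $\varphi[x,y]$ be its difference quotient and $\psi$ its primitive with $\psi(0)=0$. Put $\Psi(x,y)=\int_0^1e^{t(y-x)}dt$.

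**Proposition 5.1.** *A solution of (5.1) satisfies*
$$\Delta\operatorname{tr}\psi(s)=\sum_{j,a,b}\Psi(x_a,x_b)\,\varphi[x_a,x_b]\,|(\nabla_js)_{ab}|^2+\operatorname{tr}\big((\mathcal K_0+\varepsilon s)\varphi(s)\big),\tag{5.3}$$
$$\varepsilon|s|\le\sup|\mathcal K_0|,\qquad \varepsilon\int|s|_1\,d\mu\le\int|\mathcal K_0|_1\,d\mu .\tag{5.4}$$

*Proof.* Multiply $\sum\nabla_{\bar j}(f^{-1}\nabla_jf)=\mathcal K_0+\varepsilon s$ by $\varphi(s)$ and take the trace. Then (5.3) follows from
$$(f^{-1}\nabla_jf)_{ab}=\Psi(x_a,x_b)(\nabla_js)_{ab},\qquad (\nabla_j\varphi(s))_{ab}=\varphi[x_a,x_b](\nabla_js)_{ab}.$$
The first bound is the maximum principle for $\varphi(x)=x$. For the second, integrate (5.3) with $\varphi(x)=\tanh nx$ and let $n\to\infty$. ∎

**Proposition 5.2.** *Let $L_f$ be the linearization of (5.1) at a solution, acting on $h_f$-Hermitian endomorphisms $\xi=f^{-1}\dot f$. Then $L_f:C^{2,\nu}\to C^{\nu}$ is an isomorphism for $0<\nu<1$, and $\varepsilon\sup|\xi|_{h_f}\le\sup|L_f\xi|_{h_f}$.*

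*Proof.* With $\Delta_f$ the Laplacian of $h_f$, we have
$$L_f\xi=-\Delta_f\xi+\tfrac12[\mathcal K_f,\xi]+\varepsilon\dot s .$$
The commutator is orthogonal to $\xi$. Writing $t_{ab}=(x_a-x_b)/2$, we find
$$\operatorname{tr}(\xi\dot s)=\sum_{a,b}e^{-x_a-x_b}|\dot f_{ab}|^2\,t_{ab}\coth t_{ab}\ \ge\ \operatorname{tr}\xi^2 .$$
Thus $L_f$ is coercive. The Lax-Milgram theorem and elliptic regularity give the isomorphism, and the maximum principle gives the estimate. ∎

## 6. Construction of approximate Einstein-Hermitian metrics

### 6.1. The continuity method

**Theorem 6.1.** *Let $h_1$ be a metric on $V$ whose curvature has bounded rank, with mean curvature $\mathcal K_1$. Let $\eta\ge0$, and assume that every finite quotient $Q$ of $V$ or of $V^*$ has $c_1(Q)\cdot\omega\ge-\eta$. Then there are smooth Hilbert-Schmidt perturbations $h_\varepsilon$ of $h_1$ such that*
$$\limsup_{\varepsilon\to0}\int\operatorname{tr}\mathcal K_{h_\varepsilon}^2\,d\mu\le\frac{\eta}{\mathrm{Vol}}\Big(1+\int|\mathcal K_1|_1\,d\mu\Big).$$

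The proof has four steps.

- Step 0. Equation (5.1) has a solution for some $\varepsilon_1>0$.
- Step 1. Every solution continues to nearby values of $\varepsilon$.
- Step 2. The solution continues to all of $(0,\varepsilon_1]$.
- Step 3. If $\varepsilon\log f$ does not tend to zero, a finite quotient of negative degree appears.

### 6.2. Step 0 and Step 1

Put $h_0=h_1(e^{\mathcal K_1/\varepsilon_1}\cdot,\cdot)$. Its curvature has bounded rank, and $f=e^{-\mathcal K_1/\varepsilon_1}$ solves (5.1) for $\varepsilon=\varepsilon_1$. We take $\varepsilon_1$ so large that
$$\int|\mathcal K_0|_1\,d\mu\le1+\int|\mathcal K_1|_1\,d\mu.\tag{6.1}$$
Step 1 follows from Proposition 5.2 and the implicit function theorem applied to (5.2).

### 6.3. Step 2

Suppose that the maximal interval of continuation is $(\varepsilon_0,\varepsilon_1]$ with $\varepsilon_0>0$. By (5.4), $f$ and $f^{-1}$ are bounded. Differentiating in $\varepsilon$ gives $L_f(f^{-1}\dot f)=-s$, so $|\dot f|$ is bounded. Hence $f_\varepsilon$ converges uniformly as $\varepsilon\to\varepsilon_0$.

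Fix $\varepsilon'$ so close to $\varepsilon_0$ that $w=f_\varepsilon-f_{\varepsilon'}$ satisfies $|w|\le\delta<1$ for $\varepsilon<\varepsilon'$. Put $A=\|w\|_{C^{2,\nu}}$. The $C^\nu$ norm of the right hand side of (5.2) is at most
$$C\big(1+\|f-1\|_{C^1}\|f-1\|_{C^{1,\nu}}+\|f-1\|_{C^1}^2\|f-1\|_{C^\nu}\big).$$
By interpolation, the Hölder norm of $w$ of order $k\le2+\nu$ is at most $C\delta^{1-k/(2+\nu)}A^{k/(2+\nu)}$. The Schauder estimate therefore gives
$$A\le C\delta A+C'(1+A^{\gamma}),\qquad\gamma<1,$$
where only $C'$ depends on $\varepsilon'$. For small $\delta$ this bounds $A$. By interpolation again, $f_\varepsilon$ converges in $C^{2,\nu/2}$. The limit is a smooth solution, and Step 1 contradicts maximality.

### 6.4. Step 3

Let $m=m_\varepsilon$ be the supremum over $X$ of the spectrum of $s=\log f_\varepsilon$.

**Proposition 6.2.** *If $\varepsilon m\to\theta>0$ along a sequence $\varepsilon\to0$, then $V$ has a finite quotient $Q$ with $c_1(Q)\cdot\omega\le-\theta\,\mathrm{Vol}$.*

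*Proof.* Put $g=e^{s-m}$, so that $0<g\le1$ and $\max\|g\|=1$. Rellich's theorem fails in infinite rank, so we first show that $g$ cannot escape to infinity in the fibre.

(1) *A compact upper bound.* We have
$$\varepsilon sg\ge\varepsilon mg-\varepsilon,\qquad \tfrac12(g\mathcal K_0+\mathcal K_0g)\ge-\tfrac\theta4g^2-\theta^{-1}\mathcal K_0^2 .$$
For small $\varepsilon$, equation (5.2) then gives the operator inequality
$$\Delta g\ge\tfrac\theta2g-\theta^{-1}\mathcal K_0^2-\varepsilon .\tag{6.2}$$
Let $W$ be the smooth Hermitian Hilbert-Schmidt solution of $(\frac\theta2-\Delta)W=\theta^{-1}\mathcal K_0^2$. We claim that
$$g\le W+2\varepsilon/\theta.\tag{6.3}$$
The difference $w=W+2\varepsilon/\theta-g$ satisfies $(\frac\theta2-\Delta)w\ge0$. It is a compact operator plus the positive scalar $2\varepsilon/\theta-e^{-m}$. If the claim fails, the minimum of its spectrum over $X$ is a negative eigenvalue. Extend a unit eigenvector $v$ by radial parallel transport. At the centre we get $\langle(\Delta w)v,v\rangle=\Delta\langle wv,v\rangle\ge0$, a contradiction.

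The same extension of eigenvectors and (6.2) give $\Delta\|g\|\ge-C$ in the barrier sense. The mean value inequality on a small ball about a maximum point yields
$$\int\|g\|\,d\mu\ge c>0.\tag{6.4}$$

(2) *The $L^2_1$ bound.* For $0<\beta\le1$ put $\varphi_\beta(x)=e^{\beta(x-m)}-e^{-\beta m}$. Then
$$0\le\varphi_\beta[x,y]=e^{\beta(x-m)}\int_0^\beta e^{t(y-x)}dt\le e^{\beta(x-m)}\Psi(x,y).$$
Integrating (5.3), we obtain
$$\sum_j\int|g^{-\beta/2}\nabla_jg^\beta|^2d\mu\le-\int\operatorname{tr}\big((\mathcal K_0+\varepsilon s)\varphi_\beta(s)\big)d\mu\le\int|\mathcal K_0|_1\,d\mu.\tag{6.5}$$

(3) *Convergence.* In a local unitary trivialization, let $P_n$ be constant projections of finite rank increasing to $1$. By (6.5) and Rellich's theorem, $P_ngP_n$ is precompact in $L^2$. By (6.3),
$$\|(1-P_n)g\|^2\le\|(1-P_n)W(1-P_n)\|+2\varepsilon/\theta .$$
Hence a subsequence of $g$ converges in operator norm almost everywhere to some $g_\infty$, which is nonzero by (6.4).

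By (5.4), the number of eigenvalues of $s$ above $m/2$ is bounded. The remaining eigenvalues contribute at most $e^{-\beta m/2}|s|\to0$ to $|\varphi_\beta(s)|$. Thus $g_\infty$ has bounded rank, and $\varphi_\beta(s)\to g_\infty^\beta$ in $L^2$. If $e^{x_a-m}$ has a positive limit, then $\varepsilon x_a\to\theta$. Taking weak limits in (6.5) and using Fatou's lemma, we get
$$\nabla_jg_\infty^\beta=g_\infty^{\beta/2}b_j,\qquad\sum_j\int|b_j|^2d\mu\le-\int\operatorname{tr}\big((\mathcal K_0+\theta)g_\infty^\beta\big)d\mu .$$

(4) *The weak subbundle.* As $\beta\to0$, $g_\infty^\beta$ converges in $L^2$, and weakly in $L^2_1$, to the projection $p$ onto the image of $g_\infty$. The integer valued function $\operatorname{tr}p\in L^2_1$ is a constant $r\ge1$. The last two relations give $(1-p)\nabla_jp=0$ and
$$\int\Big(\operatorname{tr}(p\mathcal K_0)+\sum_j|\nabla_jp|^2\Big)d\mu\le-\theta r\,\mathrm{Vol}.$$
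Propositions 3.3 and 4.1 finish the proof. ∎

### 6.5. Proof of Theorem 6.1 and Theorem 1.3

The dual metrics solve (5.1) on $V^*$, with $s$ replaced by minus its transpose. Proposition 6.2 for $V$ and $V^*$ thus gives $\limsup\varepsilon\sup\|s\|\le\eta/\mathrm{Vol}$. Since $\operatorname{tr}\mathcal K_f^2\le\varepsilon\|s\|\cdot\varepsilon|s|_1$, Theorem 6.1 follows from (5.4) and (6.1).

For Theorem 1.3, take $M$ and its metric $h_1$ from Proposition 4.2. Fix a Kähler form $\omega_1$ and put $\omega=\alpha+t\omega_1$ with $0<t\le1$. In Proposition 4.2 (2) the class $c_1(G)$ is nef, so the hypothesis gives
$$c_1(Q)\cdot\omega\ge-t\,c_1(F)\cdot\omega_1 .$$
Together with Proposition 4.2 (3), this allows us to apply Theorem 6.1 with $\eta=t\,c_1(F)\cdot\omega_1$. Uniformly in $t$, the volume is bounded below and $\int|\mathcal K_1|_1d\mu=\int|\Theta_{h_1}\wedge\omega|_1$ is bounded above. Every metric satisfies $\operatorname{tr}\Theta\wedge\Theta\le\frac12\operatorname{tr}\mathcal K^2\,d\mu$, because the primitive part of $\Theta$ contributes nonpositively. Hence $-2\,\mathrm{ch}_2(F)\le Ct$, and we let $t\to0$. ∎

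## 7. Vanishing theorems on Godeaux and Campedelli surfaces

From now on $S$ is as in Theorem 1.1, and $\Gamma=\pi_1(S)$. We use three known facts.

* The group $\pi_1^{alg}(S)$ is finite. Hence finite étale covers of $S$ have $q=0$. By Malcev's theorem, finite dimensional representations of $\Gamma$ have finite image.
* A large multiple of $K$ is free and contracts exactly the $(-2)$-curves, to quotient singularities. Let $U\subset S$ be the complement of these curves. Holomorphic $1$-forms on $U$ extend to $S$ [GKKP].
* The bundle $\Omega^1_S$ is slope semistable with respect to $K$ [En].

**Lemma 7.1.** *Let $F\neq0$ be a finite quotient of a weakly mixing flat bundle on $S$. Then $K\cdot c_1(F)\ge K^2$. If equality holds, then $\mathrm{ch}_2(F)\ge0$.*

*Proof.* By Proposition 4.1, $c=c_1(F)$ is nef and numerically nonzero. The Hodge index theorem gives $K\cdot c\ge1$. If $K^2=2$ and $K\cdot c=1$, it also gives $c^2=0$, which contradicts $c^2\equiv K\cdot c\pmod2$. This proves the first assertion. It applies to every $G$ dominating $F$, so the second follows from Theorem 1.3 with $\alpha\in c_1(K)$. ∎

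**Proposition 7.2.** *For every flat unitary Hilbert bundle $E$ we have $H^0(S,\Omega^1\otimes E)=0$. In particular, $\Gamma$ has property (T).*

*Proof.* The components of a section in finite dimensional subrepresentations vanish by the first fact. So we may assume that $E$ is weakly mixing. A nonzero section gives a finite quotient $F\subset\Omega^1$ of $E^*$.

If $F$ has rank one, semistability gives $K\cdot c_1(F)\le K^2/2$, contrary to Lemma 7.1. If $F$ has rank two, then $c_1(F)=K-D$ with $D\ge0$. The lemma gives $K\cdot D=0$ and
$$\chi(F)=2+\mathrm{ch}_2(F)-\tfrac12K^2>0 .$$
But $H^0(F)\subset H^0(\Omega^1)=0$. Moreover $F=\Omega^1$ on $U$ minus a finite set, so an element of $H^2(F)^*=\operatorname{Hom}(F,K)$ defines a holomorphic $1$-form on $U$, which must vanish. Thus $\chi(F)\le0$, a contradiction.

A finitely generated group without property (T) has a unitary representation with nonzero reduced first cohomology ([Sh], after Mok and Korevaar-Schoen). By Hodge theory, this would give a nonzero holomorphic $1$-form with values in that representation or its conjugate. ∎

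**Proposition 7.3.** *Let $E$ be weakly mixing, and let $0\ne\sigma\in H^0(S,K\otimes E)$ vanish at a point of $U$. Then $K^2=2$, and the zero scheme of $\sigma$ is a single reduced point.*

*Proof.* The image of $E^*\to K$ is $K(-D)\otimes I_Z$, with $D\ge0$ and $Z$ finite. Lemma 7.1 gives $K\cdot D=0$ and $2\operatorname{length}Z\le K^2+D^2$. So $D$ misses $U$, and $Z\neq\emptyset$. Since $D^2\le-2$ unless $D=0$, the result follows. ∎

## 8. The canonical map of the universal cover

Throughout this section we assume that $\Gamma$ is infinite. By Proposition 7.2 it is not amenable.

### 8.1. Square integrable canonical forms

Let $Y\to S$ be the universal cover, with metrics pulled back from $S$. Let $\mathcal E$ be the flat bundle whose fibre at $x$ is $\ell^2$ of the preimage of $x$. Deck transformations make each fibre a Hilbert $\Gamma$-module of dimension $1$. The spaces
$$N=H^0(S,K\otimes\mathcal E),\qquad N_2=H^0(S,K^{\otimes2}\otimes\mathcal E)$$
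consist of the square integrable holomorphic sections on $Y$. Atiyah's $L^2$ index theorem [At] gives
$$\dim N=1,\qquad\dim N_2=K^2+1.\tag{8.1}$$
Indeed, the higher reduced cohomology of $K$ vanishes by Proposition 7.2 and because $Y$ has infinite volume. That of $K^{\otimes2}$ vanishes by the $L^2$ Kawamata-Viehweg theorem [Ko, Chapter 11].

For a finite subscheme $\xi\subset S$, let $\mathrm{ev}_\xi:N\to H^0(\xi,K\otimes\mathcal E)$ be the restriction map.

**Lemma 8.1.** *If $\xi$ meets $U$ and has length $K^2$, then $\mathrm{ev}_\xi$ is bounded below.*

*Proof.* Otherwise there are unit vectors $a_n\in N$ with $\mathrm{ev}_\xi a_n\to0$. As sections of $K\otimes\mathcal E$ they are bounded with all derivatives. Their ultralimit is a holomorphic section of norm one which vanishes on $\xi$. Its values generate a separable subrepresentation of an ultrapower of the regular representation $\lambda$.

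This subrepresentation is weakly contained in $\lambda$, and therefore weakly mixing. Indeed, if a finite dimensional $\rho\neq0$ is weakly contained in $\lambda$, then so is $1\subset\rho\otimes\bar\rho$, and $\Gamma$ is amenable. We have thus contradicted Proposition 7.3. ∎

**Lemma 8.2.** *Let $N_0\subset N$ be a closed submodule whose sections take values in $K\otimes\mathcal E_0$, where $\mathcal E_0\subset\mathcal E$ is a nonzero flat bundle of submodules. Then $\mathrm{ev}_x:N_0\to(K\otimes\mathcal E_0)_x$ fails to be invertible at infinitely many points of $U$.*

*Proof.* Where $\mathrm{ev}_x$ is invertible, Subsection 2.2 shows that
$$dd^c\log(\det\mathrm{ev}_x)^2=-\dim\mathcal E_0\cdot\Theta_K .\tag{8.2}$$
A general curve $C\in|nK|$, $n\gg0$, lies in $U$ and avoids any given finite set. If the lemma were false, integration over $C$ would give $K\cdot C=0$. ∎

**Proposition 8.3.** *We have $K^2=2$, and $N$ has no base point on $Y$.*

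*Proof.* If $K^2=1$, then Lemma 8.1 and (8.1) make $\mathrm{ev}_x$ invertible on all of $U$. If $K^2=2$ and there is a base point over $x_0$, then $\mathrm{ev}_{x_0}=0$. Taking $\xi=\{x_0,x\}$ then makes $\mathrm{ev}_x$ invertible on $U\setminus\{x_0\}$. Both conclusions contradict Lemma 8.2. ∎

This already proves Theorem 1.1 for Godeaux surfaces.

### 8.2. The degree of the canonical map

We now have $K^2=2$ and a holomorphic map $\Phi:Y\to\mathbb P(N^*)$. Let $\{a_i\}$ be an orthonormal basis of $N$. The function $B=\sum|a_i|^2$ is smooth, positive and $\Gamma$-invariant. Elements of $N$ tend to zero at infinity, uniformly on compact subsets of $N$. Applying this to the reproducing kernels, we see that the analytic set $\{(y,y'):\Phi(y)=\Phi(y')\}$ is compact modulo $\Gamma$. A curve in a fibre of $\Phi$ has $K$-degree zero, so it lies over a $(-2)$-curve. Therefore the general fibre of $\Phi$ is finite, say with $d$ points.

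**Proposition 8.4.** *We have $d=2$.*

For a finite cover this is the equality case of Noether's inequality, which is proved by cutting with general canonical curves. On $Y$ we cut with random curves.

Let $f_1,\dots,f_4$ be independent copies of $\sum\zeta_ia_i$, where the $\zeta_i$ are independent standard complex Gaussian variables. Almost surely they are holomorphic sections of $K_Y$, and their law is $\Gamma$-invariant. Statements below hold almost surely. By Sard's theorem, $D=\{f_1=0\}$ is smooth and $f_2|_D$ has simple zeros. Let $Z$ be the set of these zeros.

Since $\mathbb E\log|f_i|^2-\log B$ is constant, the Poincaré-Lelong formula gives (cf. [EK])
$$\mathbb E[D]=\omega_B,\qquad\mathbb E[Z]=\omega_B^2,\qquad\text{where }\ \omega_B=\Theta_K+dd^c\log B.\tag{8.3}$$
In particular $Z$ avoids any given null set, so it is a union of fibres of $\Phi$ with $d$ points each.

**Lemma 8.5.** *No nonzero element of $N$ vanishes on $Z$.*

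*Proof.* First, $D$ has no compact component. Such a component has normal bundle $K$, so it is not a $(-2)$-curve, and hence its normal bundle is ample. Nori's weak Lefschetz theorem [No] states that if a connected manifold, étale over a projective surface, contains a compact curve with ample normal bundle, then its fundamental group has image of finite index. Applied to $Y$, this would make $\Gamma$ finite.

Let $\{b_i\}$ be an orthonormal basis of the subspace of $N$ vanishing on $Z$. The functions $b_i/f_2$ are holomorphic on $D$. So
$$u=\log\Big(1+\sum|b_i/f_2|^2\Big)$$
is subharmonic on $D$, and $0\le u\le\log(1+B/|f_2|^2)$. Since $f_2$ is independent of $D$, the current $\mathbb E(u[D])$ has locally finite mass. It is invariant and descends to $S$. Its $dd^c$ is an exact positive measure on $S$, hence zero. Thus $u$ is harmonic, which forces each $b_i/f_2$ to be locally constant on $D$.

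Given $f_1$, choose in each component of $D$ a sequence tending to infinity. Along it $b_i\to0$, whereas $f_2$ almost surely does not tend to zero. Hence $b_i=0$ on $D$.

Now $\log(1+\sum|b_i/f_1|^2)$ is plurisubharmonic on $Y$, and its expectation is bounded and invariant. The same argument shows that each $b_i/f_1$ is constant, and then that $b_i=0$. ∎

*Proof of Proposition 8.4.* Let $\Omega$ be the probability space of $(f_1,\dots,f_4)$. Equivariant random Hilbert spaces are modules over $L^\infty(\Omega)\rtimes\Gamma$. The constant families $N$ and $N_2$ have dimensions $1$ and $3$. The dimension of $\ell^2(Z)$ is the expected number of points of $Z$ in a fundamental domain, which is $2$ by (8.3).

Trivialize $K_Y$ by an invariant measurable unit frame. Consider the restrictions $N\to\ell^2(Z)$ and $N_2\to\ell^2(Z)$, and the multiplications $f_i:N\to N_2$. With their maximal domains these maps are closed. They are densely defined, because the image of a fixed vector has finite expected square norm. Let $P_1$ and $P_2$ be the projections onto the closures of the images of the two restrictions.

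Lemma 8.5 gives $\tau(P_1)=1$. The restriction of $N$ to each fibre of $\Phi$ has rank one, so $\tau(P_1)\le2/d$. Hence $d\le2$.

The map $(a,b)\mapsto f_1a+f_2b$ is injective. Indeed, differentiating $f_1a+f_2b=0$ along $Z$ gives $a|_Z=b|_Z=0$. Its image vanishes on $Z$, so
$$\tau(P_2)\le3-2=\tau(P_1).$$

We now show that the image of $P_1$ has a large stabilizer, in the spirit of the linear Kneser theorem [HLX]. For $t\in\mathbb C$, multiplication by $f_4-tf_3$ is injective on $\ell^2(Z)$, and $(1-P_2)(f_4-tf_3)P_1=0$. Comparing dimensions gives $(1-P_1)(f_4-tf_3)^{-1}P_2=0$. We also have $(1-P_2)f_3P_1=0$. So the function $\varphi=f_4/f_3$ on $Z$ satisfies
$$(1-P_1)(\varphi-t)^{-1}P_1=0 .$$
Since $f_3$ and $f_4$ are independent of $Z$, the norm of $(\varphi-t)^{-1}$ in $L^1(\tau)$ equals $2\,\mathbb E|\zeta_1/(\zeta_2-t\zeta_1)|$, which is bounded in $t$. For $\chi\in C_c^\infty(\mathbb C)$, the Cauchy-Pompeiu formula
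$$\chi(\varphi)=\frac1\pi\int_{\mathbb C}\frac{\partial\chi}{\partial\bar t}\,(\varphi-t)^{-1}\,dA(t)$$
therefore holds in $L^1(\tau)$. It gives $(1-P_1)\chi(\varphi)P_1=0$. Using $\bar\chi$ as well, we see that $P_1$ commutes with every $\chi(\varphi)$.

If $d=1$, then $\varphi$ is injective on $Z$, so $P_1$ is diagonal. As $N$ has no base point, $P_1=1$. This contradicts $\tau(P_1)=1<2$. ∎

### 8.3. Proof of the main theorem

Suppose that $\Gamma$ is infinite. By Propositions 8.3 and 8.4, $K^2=2$ and $\Phi$ has degree two. Exchanging the two points of a general fibre defines a bimeromorphic involution $\iota$ of $Y$ which commutes with $\Gamma$. The induced map $\bar\iota$ of the minimal surface $S$ is biregular, and hence so is $\iota$. Since $\Phi\circ\iota=\Phi$, the ratio $\iota^*a/a$ is independent of $a\in N\setminus\{0\}$. It is an invariant holomorphic function, so it is a constant $\pm1$.

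*Case 1: $\bar\iota=\mathrm{id}$.* Then $\iota$ is a central element of $\Gamma$, and $N$ takes values in $K\otimes\mathcal E_0$ for an eigenbundle $\mathcal E_0$ of dimension $\frac12$. Fix $x_0\in U$ and put $N_0=\ker\mathrm{ev}_{x_0}$, so that $\dim N_0\ge\frac12$. By Lemma 8.1, the map $\mathrm{ev}_x:N_0\to(K\otimes\mathcal E_0)_x$ is bounded below for every $x\in U\setminus\{x_0\}$, and hence invertible. This contradicts Lemma 8.2.

*Case 2: $\bar\iota\neq\mathrm{id}$.* The fixed locus consists of $k$ isolated points and a smooth curve $R=\sum R_i$. The holomorphic Lefschetz formula for $\mathcal O_S$ gives $k-K\cdot R=4$. For $K^{\otimes2}$ it shows that the trace of $\bar\iota$ on the three dimensional space $H^0(S,K^{\otimes2})$ is $(k+3K\cdot R)/4=1+K\cdot R$. Hence
$$K\cdot R\le2.\tag{8.4}$$

If $x\in U$ is not fixed, then $\mathrm{ev}_x$ and $\mathrm{ev}_{\bar\iota x}$ differ by an isomorphism. Lemma 8.1 then shows that $\mathrm{ev}_x$ is invertible.

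Near a point of $R_i\cap U$, choose coordinates with $\bar\iota(z,t)=(z,-t)$. Trivialize $K$ by $dz\wedge dt$ and $\mathcal E$ by flat sections. Then $\mathrm{ev}(z,-t)=J\,\mathrm{ev}(z,t)$ for a constant $\Gamma$-equivariant unitary involution $J$. If $p_\pm$ are its eigenprojections, we can write
$$\mathrm{ev}=(p_++t\,p_-)A$$
with $A$ holomorphic. Along $t=0$ we have $(\mathrm{ev},\partial_t\mathrm{ev})=(p_+A,\,p_-A)$. Lemma 8.1, applied to the subscheme of length two in the $t$-direction, shows that $A$ is invertible there. Thus
$$\det\mathrm{ev}=|t|^{w_i}\det A,\qquad w_i=\tau(p_-).$$
We have $w_i<1$, because $N$ has no base point.

Take a general curve $C\in|nK|$ in $U$ which is transverse to $R$ and avoids the isolated fixed points. Formula (8.2) and the Poincaré-Lelong formula on $C$ give
$$2=K^2=\sum_{R_i\cap U\ne\emptyset}w_i\,K\cdot R_i .$$
By (8.4) the right hand side is less than $2$. This contradiction shows that $\Gamma$ is finite. ∎
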